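\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title{Locality of Mixed Characteristic Polynomials and the Distributed Kadison--Singer Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The method of interlacing families of Marcus, Spielman and Srivastava produces Ramanujan signings, as well as the partitions that solve the Kadison--Singer problem. It fixes random vectors one at a time, and every choice depends on the whole input. We show that when the vectors are locally supported on a graph, the choices can be made locally at the cost of a factor $1+\epsilon$ in the norm. This gives a deterministic distributed algorithm with a polylogarithmic number of rounds on every graph, and a Baire measurable solution on every Borel graph of bounded degree. On Borel graphs of polynomial growth the solution can be Borel. In general $\Omega(\log n)$ rounds are necessary and no Borel solution exists.

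The results follow from a locality theorem for the largest root of a mixed characteristic polynomial, whose error does not depend on the dimension.
\end{abstract}

\section{Introduction}

This paper asks whether the objects produced by interlacing families can be constructed locally. Marcus, Spielman and Srivastava proved that every bipartite graph of maximum degree $\Delta\ge2$ has a signing of norm at most $2\sqrt{\Delta-1}$~\cite{MSS1}. They also proved that short vectors in isotropic position can be split into two nearly equal halves, which solves the Kadison--Singer problem~\cite{MSS2}. Both proofs start from a sum of independent random rank one matrices. They fix the summands in turn, never increasing the largest root of the expected characteristic polynomial. Sequential algorithms built on this method include those of Cohen~\cite{Cohen} and of Anari, Oveis Gharan, Saberi and Srivastava~\cite{AOSS}.

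Locality has two standard meanings. In the LOCAL model of distributed computing~\cite{Linial}, each node must decide after seeing a neighborhood of small radius. In descriptive combinatorics the graph is infinite, and the decision must be a Borel, measurable or Baire measurable function of the node. The two theories are closely related~\cite{Bern}, and in both the Lov\'asz local lemma has been studied in depth.

Much less is known about interlacing families. Independent random signs need no communication, and they are nearly optimal on regular graphs with few short cycles~\cite{MOP}. They fail on a large disjoint union of copies of $K_{\Delta,\Delta}$. The local lemma argument of Bilu and Linial~\cite{BL} applies to all graphs but gives the weaker bound $O(\sqrt{\Delta\log^3\Delta})$. The distributed sparsifiers of Koutis and Xu~\cite{KX} lose powers of $\log n$. Popa and Vaes~\cite{PV} transferred the Kadison--Singer theorem to amenable measured equivalence relations, with an exceptional set of small measure. We know of no earlier distributed, Borel or Baire measurable construction that attains the bounds of~\cite{MSS1,MSS2}. Cutting the graph into pieces of small diameter and solving each piece separately does not attain them, because the errors of the pieces meeting at a node add up.

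We show that the bounds can be attained up to a factor $1+\epsilon$. Corollary~\ref{cor:local} gives a deterministic algorithm for all graphs, with no restriction on the degrees. For fixed $\epsilon$ and polynomially many vectors it takes $\tilde O(\log^{7/2}n)$ rounds. Corollary~\ref{cor:borel} gives the Baire measurable and Borel versions. Both follow from our main technical result, Theorem~\ref{thm:main}. It says that many vectors can be added to a system at once if each of them is harmless inside a ball around it.

Proposition~\ref{prop:lower} shows that $\Omega(\log n)$ rounds are needed, that the dependence on $\epsilon$ is optimal up to a logarithm, and that Baire measurable cannot be replaced by Borel in general. We do not determine the exact power of $\log n$. As usual in the LOCAL model, computation at a node is free, and we make no claim about sequential running time.

For a deterministic matrix, a statement like Theorem~\ref{thm:main} follows from the IMS localization formula~\cite{Simon}. The largest root of an expected characteristic polynomial comes with no eigenvector to localize, so we argue differently. Whether a vector can be added is decided by a logarithmic derivative of the polynomial. This derivative is the Stieltjes transform of a positive measure, whose low moments depend only on a ball around the vector. A Chebyshev polynomial then shows that the rest of the graph can be compensated for by raising a barrier by an exponentially small amount, on that ball alone.

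Several ingredients come from earlier work. The barrier method and the facts in Section~\ref{sec:prelim} are from~\cite{BSS,MSS2}. That low order coefficients of the logarithm of a multiplicative graph polynomial involve only small connected subgraphs appears in Csikv\'ari and Frenkel~\cite{CF} and Patel and Regts~\cite{PR}. Gamarnik~\cite{Gam} and Regts~\cite{Regts} combined this with absence of zeros to bound the effect of distant boundary conditions, and Lemma~\ref{lem:moments} adapts the connectedness argument to our polynomial. Chebyshev polynomials were applied to interlacing families in~\cite{AOSS}.

Section~\ref{sec:model} defines the model and gives examples. Section~\ref{sec:main} states the main theorem and derives its consequences. Section~\ref{sec:prelim} collects facts on stable polynomials, and Section~\ref{sec:proof} proves the theorem.

Graphs are locally finite. We write $d(u,v)$ for the graph distance, and $B(U,R)$ for the set of nodes within distance $R$ of a node or set $U$. The graph $G^R$ joins distinct nodes at distance at most $R$. The notation $A\succeq0$ means that $A$ is positive semidefinite, and $\partial_A$ is the derivative in the direction of the matrix $A$. Logarithms are natural, and $\tilde O$ hides powers of $\log\log n$.

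\section{Random vectors on graphs and interlacing families}\label{sec:model}

Let $G$ be a graph with node set $V$. Attach to each node $v$ a finite-dimensional complex Hilbert space $H_v$, which may be zero. For $U\subset V$ let $H_U=\bigoplus_{v\in U}H_v$, and let $P_U$ be the orthogonal projection onto $H_U$. A \emph{system} $\cS$ on $G$ consists of the following.
\begin{itemize}
\item A deterministic block matrix $M_0\succeq0$ whose $(u,v)$ block vanishes when $d(u,v)>2$.
\item Independent random vectors $r_e$, each taking finitely many values. Each has a \emph{home} $h(e)\in V$ and takes its values in $H_{B(h(e),1)}$. Every node is the home of finitely many vectors.
\end{itemize}
The associated random matrix is
\[
M=M_0+\sum_e r_er_e^*.
\]
The \emph{restriction} $\cS|_U$ is the system on $G$ obtained by replacing $H_v$ by zero for $v\notin U$, $M_0$ by $P_UM_0P_U$, and every $r_e$ by $P_Ur_e$. A system is \emph{finite} if $H_V$ is finite-dimensional. For a finite system put
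\[
Q(Y)=\E\det(Y-M),
\]
a polynomial in the entries of a matrix $Y$ on $H_V$. Then $y\mapsto Q(yI)$ is the mixed characteristic polynomial of~\cite{MSS2}. Its roots are real, and we let $\lambda(\cS)$ be the largest one. If $H_V=0$ we set $Q=1$ and $\lambda(\cS)=0$. For a general system, $\lambda(\cS)$ is the supremum of $\lambda(\cS|_U)$ over finite $U$.

To \emph{fix} a vector is to replace it by one of its values. An \emph{assignment} $\sigma$ fixes all vectors. It gives a deterministic matrix $M^\sigma$, and $\lambda$ of the resulting system equals $\|M^\sigma\|$.

\subsection{The interlacing method}

The method rests on the following facts, which we reprove in Section~\ref{sec:prelim}.

\begin{prop}\label{prop:mss}
For a finite system, $\lambda$ does not increase under restriction or under deletion of vectors. Any set of vectors can be fixed in such a way that $\lambda$ does not increase.
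\end{prop}

We also use the bound of~\cite[Theorems 4.1 and 5.1]{MSS2}:
\begin{equation}\label{eq:mss}
\E M=I\ \text{ and }\ \E\|r_e\|^2\le\delta\ \text{ for all }e
\quad\Longrightarrow\quad \lambda(\cS)\le(1+\sqrt\delta)^2 .
\end{equation}
It is stated there for finite systems with $M_0=0$. To get~\eqref{eq:mss}, restrict to a finite set and write $M_0$ as a sum of deterministic rank one matrices of trace at most $\delta$.

Call an assignment \emph{$\epsilon$-good} if $\|M^\sigma\|\le(1+\epsilon)\lambda(\cS)$. Our goal is to find such an assignment locally.

\subsection{Examples}

\subsubsection*{Ramanujan signings}
Let $G$ have degrees at most $\Delta\ge2$, and let $H_v=\C$ with basis vector $\mathbf 1_v$. For an edge $e=uv$ let $r_e=\mathbf 1_u+s_e\mathbf 1_v$, where $s_e$ is a uniform sign. The home of $e$ is one of its ends. Let $M_0$ be diagonal with entries $\Delta-\deg v$. Then $M=\Delta I+A_s$, where $A_s$ is the signed adjacency matrix.

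The expected characteristic polynomial of $A_s$ is the matching polynomial~\cite{GGut}, whose roots are at most $2\sqrt{\Delta-1}$~\cite{HL}. So $\lambda(\cS)\le\Delta+2\sqrt{\Delta-1}\le2\Delta$. An $\epsilon/(2\Delta)$-good assignment is therefore a signing with
\[
A_s\preceq(2\sqrt{\Delta-1}+\epsilon)I .
\]
For bipartite $G$ this bounds $\|A_s\|$, and hence all new eigenvalues of the associated $2$-lift.

\subsubsection*{Kadison--Singer partitions}
Let $w_e\in H_{B(h(e),1)}$ be deterministic vectors with $\|w_e\|^2\le\delta$ and $S=\sum_ew_ew_e^*\preceq I$. Double each space $H_v$. Let $r_e$ be $\sqrt2(w_e,0)$ or $\sqrt2(0,w_e)$ with equal probability, and let $M_0=(I-S)\oplus(I-S)$. Then $\E M=I$.

Recording the choices by signs $s_e$, we have $M^\sigma=(I+X)\oplus(I-X)$ with $X=\sum_es_ew_ew_e^*$. By~\eqref{eq:mss}, an $\epsilon$-good assignment satisfies
\[
\Big\|\sum_es_ew_ew_e^*\Big\|\le(1+\epsilon)(1+\sqrt{2\delta})^2-1 .
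\]
For instance, take $w_{uv}=(\mathbf 1_u-\mathbf 1_v)/\sqrt{2\Delta}$ and $\epsilon=\delta=1/\Delta$. This splits the edges of $G$ into two unweighted graphs whose Laplacians differ by $O(\sqrt\Delta)$ in norm.

\subsubsection*{Orientations}
Let $G$ be $18$-regular, $H_v=\C$ and $M_0=0$. Let $r_{uv}$ be $\mathbf 1_u$ or $\mathbf 1_v$ with equal probability. An assignment is an orientation, and $M^\sigma$ is the diagonal matrix of in-degrees. Applying~\eqref{eq:mss} to $M/9$ gives $\lambda(\cS)\le16$. So a $\frac1{10}$-good assignment is an orientation with no sink.

\subsection{Local constructions}

In the LOCAL model, the $n$ nodes of $G$ have distinct identifiers of $O(\log n)$ bits. In each round they exchange arbitrary messages with their neighbors. A node initially knows its rows of $M_0$ and the laws of the vectors whose home it is. It also knows $n$, $\epsilon$ and the bounds on the system that appear in the statements below. It must output values for its own vectors.

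A \emph{Borel graph} has a Polish space as its node set and a Borel set of edges. A system on it is \emph{Borel} if $H_v=\C^{n(v)}$ and the dimensions, the blocks of $M_0$, and the lists of values and probabilities of the vectors are Borel functions of the nodes.

A graph has \emph{subexponential growth} if $\sup_v|B(v,R)|=e^{o(R)}$. A Borel graph has \emph{finite asymptotic separation index}~\cite{CJMST} if there is a $\chi$ such that, for every $R$, the nodes can be partitioned into $\chi$ Borel sets, each inducing only finite components in $G^R$. Borel graphs of polynomial growth have this property~\cite{BY}.

A graph has \emph{doubling constant} $D$ if, for all real $r>0$, every ball of radius $2r$ is covered by $D$ balls of radius $r$. Grids of a fixed dimension are an example.

\section{Locality of the largest root. Main result}\label{sec:main}

For a set $F$ of vectors, let $\cS\setminus F$ be the system with these vectors deleted.

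\begin{theorem}\label{thm:main}
Let $\cS$ be a system and $F$ a set of its vectors. Let $\lambda>0$ and $0<\eta\le1/2$, let $\ell,m\ge1$ be integers with
\begin{equation}\label{eq:cond}
16m\le\eta^2e^{2\ell\sqrt\eta},
\end{equation}
and put $R=4\ell+3$. Suppose that
\begin{enumerate}
\item[(i)] $\lambda(\cS\setminus F)\le\lambda$;
\item[(ii)] $\lambda(\cS|_{B(h(e),R)})\le\lambda$ for every $e\in F$;
\item[(iii)] for every node $v$, at most $m$ vectors of $F$ have their home in $B(v,R)$.
\end{enumerate}
Then $\lambda(\cS)\le(1+2\eta)\lambda$.
\end{theorem}

Neither the dimension nor the size of $F$ appears in the statement. Some condition like (iii) is necessary. Take for $F$ all the deterministic vectors $\mathbf 1_u+\mathbf 1_v$ on the edges of a $\Delta$-regular graph of large girth. Every ball then has $\lambda\le\Delta+2\sqrt{\Delta-1}$, while the whole system has $\lambda=2\Delta$.

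We use the theorem through the following operation. Consider a family of finite sets of nodes, called \emph{clusters}, at pairwise distance greater than $R+1$. In a \emph{rounding step}, each cluster $C$ fixes the vectors with home in $C$ so as to minimize $\lambda$ of the restriction to $B(C,R)$. All clusters act simultaneously, and $C$ needs only the data in $B(C,R+1)$.

\begin{coro}\label{cor:step}
Let $\eta,\ell,m,R$ be as in Theorem~\ref{thm:main}. Suppose the set $F$ of vectors fixed in a rounding step satisfies (iii). Then the step multiplies $\lambda(\cS)$ by at most $1+2\eta$.
\end{coro}

\begin{proof}
Let $\cS'$ be the new system, and take any $\lambda>\lambda(\cS)$. Since $\cS'\setminus F=\cS\setminus F$, condition (i) holds for $\cS'$ by Proposition~\ref{prop:mss}. Vectors with home in other clusters vanish on $B(C,R)$. So the same proposition gives
\[
\lambda(\cS'|_{B(C,R)})\le\lambda(\cS|_{B(C,R)})\le\lambda .
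\]
Restricting further gives (ii). Apply Theorem~\ref{thm:main} to $\cS'$ and let $\lambda\downarrow\lambda(\cS)$.
\end{proof}

\begin{coro}\label{cor:local}
Let $0<\epsilon\le1$.
\begin{enumerate}
\item[(a)] For every system with at most $m$ vectors on an $n$-node graph, an $\epsilon$-good assignment can be found deterministically in
\[
\epsilon^{-1/2}\log(2m/\epsilon)\cdot\tilde O(\log^{5/2}n)
\]
rounds of the LOCAL model.
\item[(b)] If the graph has doubling constant $D$ and each node is the home of at most $k$ vectors, then $O(\log^*n)$ rounds suffice. The implied constant depends on $D$, $k$ and $\epsilon$.
\end{enumerate}
\end{coro}

\begin{proof}
(a) We use a network decomposition. There is a deterministic algorithm which, in $\tilde O(\log^2n)$ rounds, partitions any $n$-node graph into clusters of diameter $O(\log n)$ and colors them with $\chi=O(\log n)$ colors, so that adjacent clusters have different colors. This is due to Ghaffari and Grunau~\cite{GG}, improving on Rozho\v n and Ghaffari~\cite{RG}.

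Put $\eta=\epsilon/(4\chi)$, and let $\ell$ be the least integer satisfying~\eqref{eq:cond}. Then $R=O(\eta^{-1/2}\log(2m/\eta))$. Decompose $G^{R+1}$, which takes $R\cdot\tilde O(\log^2n)$ rounds. For each color in turn, perform a rounding step with the clusters of that color. A step takes $O(R\log n)$ rounds. At the end all vectors are fixed, and by Corollary~\ref{cor:step} the value of $\lambda$ has grown by a factor of at most
\[
(1+2\eta)^\chi\le e^{\epsilon/2}\le1+\epsilon .
\]

(b) Put $\chi=D^3$ and $\eta=\epsilon/(4\chi)$. Balls have size polynomial in the radius. Hence some constant $\ell$ satisfies~\eqref{eq:cond} with $m=k\max_v|B(v,R)|$. Compute a maximal independent set of $G^R$, and assign each node to a nearest member of it. This defines the clusters.

If two clusters are within distance $R+1$, their centers are within distance $4R$. A ball of radius $4R$ contains at most $D^3$ centers. So the clusters can be colored with $\chi$ colors, with clusters of the same color more than $R+1$ apart. The independent set and the coloring are computed on graphs of bounded degree, which takes $O(\log^*n)$ rounds~\cite{Linial}. Finish as in (a).
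\end{proof}

\begin{coro}\label{cor:borel}
Let $\cS$ be a Borel system on a Borel graph $G$ of bounded degree, with at most $k$ vectors per home, and let $0<\epsilon\le1$.
\begin{enumerate}
\item[(a)] There is a comeager Borel set $X$, which is a union of components of $G$, and a Borel assignment $\sigma$ on $X$ with $\|P_XM^\sigma P_X\|\le(1+\epsilon)\lambda(\cS)$.
\item[(b)] If $G$ has subexponential growth and finite asymptotic separation index, there is a Borel $\epsilon$-good assignment on all of $G$. This holds in particular if $G$ has polynomial growth.
\end{enumerate}
\end{coro}

\begin{proof}
A rounding step with a Borel family of clusters is a Borel operation. Each cluster minimizes over a finite set, and ties can be broken using a Borel linear order of the nodes.

(a) For $j\ge1$ put $\eta_j=\epsilon2^{-j-2}$. Choose $\ell_j$ satisfying~\eqref{eq:cond} with $m=k$ and $\eta=\eta_j$, and let $R_j=4\ell_j+3$. By a lemma of Marks and Unger~\cite[Lemma 3.1]{MU}, there are Borel sets $X_j$ with two properties. Distinct points of $X_j$ are more than $2R_j$ apart, and $X=\bigcup_jX_j$ is comeager and a union of components.

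At stage $j$, perform a rounding step of radius $R_j$ whose clusters are the single points of $X_j$. Condition (iii) holds with $m=k$. So after every stage $\lambda$ is at most
\[
\prod_j(1+2\eta_j)\,\lambda(\cS)\le(1+\epsilon)\lambda(\cS).
\]
For finite $U\subset X$, all vectors that touch $U$ are fixed after finitely many stages. Hence $\|P_UM^\sigma P_U\|\le(1+\epsilon)\lambda(\cS)$.

(b) Let $\chi$ be as in the definition of the index, and put $\eta=\epsilon/(4\chi)$. By subexponential growth,~\eqref{eq:cond} holds with $m=k\sup_v|B(v,R)|$ once $\ell$ is large. Partition the nodes into $\chi$ Borel sets with finite components in $G^{R+1}$. Perform one rounding step for each set, with these components as clusters.
\end{proof}

Applied to the examples, the two corollaries give near-Ramanujan signings and Kadison--Singer partitions in each of these settings. We now turn to the limits of such constructions.

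\begin{prop}\label{prop:lower}
\begin{enumerate}
\item[(a)] For $\epsilon=1/10$ and graphs of degree $18$, finding an $\epsilon$-good assignment requires $\Omega(\log n)$ rounds deterministically and $\Omega(\log\log n)$ rounds with randomization. There is also a Borel system on an $18$-regular Borel graph with no Borel $\epsilon$-good assignment.
\item[(b)] On graphs of maximum degree $2$, a deterministic algorithm requires $\Omega(\min(n,\epsilon^{-1/2}))$ rounds as $n\to\infty$ and $\epsilon\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By the third example, such an assignment gives an orientation with no sink. On regular graphs of any fixed degree at least $3$, finding one takes $\Omega(\log\log n)$ randomized rounds~\cite{Brandt} and $\Omega(\log n)$ deterministic rounds~\cite{CKP}. In each such degree there is a regular Borel graph with no Borel orientation of this kind~\cite{Marks}; see also~\cite{BCG}.

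(b) Consider the signing system with $\Delta=2$ on a cycle of length $k$ together with isolated nodes. The largest root of the matching polynomial is $2\cos(\pi/2k)$, so $\lambda(\cS)=4\cos^2(\pi/4k)$. A signing with an even number of minus signs has $\|M^\sigma\|=4$. If $\epsilon\le1/(2k^2)$, an $\epsilon$-good signing must therefore have an odd number of minus signs.

Suppose an algorithm uses $t$ rounds. Put $L=2t+4$, and suppose that $3L\le n$ and $\epsilon\le1/(18L^2)$. Take three directed paths $a,b,c$ of $L$ nodes each, with disjoint identifiers. Let the home of each edge be its tail.

Let $\pi(a,b)$ be the number of minus signs output by the second half of $a$ and the first half of $b$ when $b$ follows $a$ on a cycle. This number does not depend on the rest of the cycle. Run the algorithm on the five cycles $ab$, $bc$, $ca$, $abc$, $acb$, each padded to $n$ nodes. Each of the six values of $\pi$ is counted twice, so the total number of minus signs is even. But it is a sum of five odd numbers, a contradiction.
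\end{proof}

\section{Some preliminary results}\label{sec:prelim}

In this section all systems are finite. Let $\cS^+$ be obtained from $\cS$ by adding an independent vector $r$, and put $A=\E\,rr^*$. The determinant is affine along rank one directions, so the polynomial of $\cS^+$ is
\begin{equation}\label{eq:add}
Q^+=Q-\partial_AQ .
\end{equation}

\begin{lemma}\label{lem:stable}
If $\im Y=(Y-Y^*)/2i$ is positive definite, then $Q(Y)\ne0$. Moreover $\im\big(\partial_AQ(Y)/Q(Y)\big)\le0$ for every $A\succeq0$.
\end{lemma}

\begin{proof}
Suppose the first claim holds for $Q$. Then the zeros $z_j$ of $z\mapsto Q(Y+zA)$ have negative imaginary part. So $\partial_AQ(Y)/Q(Y)=-\sum_j1/z_j$ either vanishes or has negative imaginary part. This proves the second claim for $Q$, and by~\eqref{eq:add} the first claim for $Q^+$. Induction starts from $\det(Y-M_0)$.
\end{proof}

For Hermitian $Y$, the polynomial $y\mapsto Q(Y+yI)$ is thus real, monic and real-rooted. Define the region above the roots by
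\[
\cR(\cS)=\{Y\text{ Hermitian}:\ Q(Y+yI)>0\text{ for all }y\ge0\}.
\]
It is open, and when $H_V\ne0$ it contains $yI$ exactly if $y>\lambda(\cS)$. We write $Q_U$ for the polynomial of $\cS|_U$, and $Y_U$ for the compression of $Y$ to $H_U$.

\begin{lemma}\label{lem:region}
Let $Y\in\cR(\cS)$ and $U\subset V$.
\begin{enumerate}
\item[(a)] If $A\succeq0$, then $Y+A\in\cR(\cS)$ and $Q(Y+A)\ge Q(Y)$.
\item[(b)] $Y_U\in\cR(\cS|_U)$.
\item[(c)] If $A=P_UAP_U\succeq0$, then
\[
g(y):=\frac{\partial_AQ}{Q}(Y+yP_U)=\int\frac{\mu(ds)}{y-s},
\]
where $\mu$ is a positive measure of mass $\tr A$. It is carried by the real zeros of $y\mapsto Q(Y+yP_U)$, which are negative.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (c) for $U=V$. The real rational function $g$ has $\im g\le0$ in the upper half-plane, and $yg(y)\to\tr A$ at infinity. Such a function has only simple real poles with positive residues, and the residues sum to $\tr A$. The poles are zeros of $Q(Y+yI)$, and so they are negative. In particular,
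\begin{equation}\label{eq:pos}
\partial_AQ\ge0\quad\text{on }\cR(\cS).
\end{equation}

(a) As long as $Y+sA$ stays in $\cR(\cS)$, inequality~\eqref{eq:pos} shows that $Q(Y+sA+yI)$ is nondecreasing in $s$ for every $y\ge0$. So $Y+sA$ would still belong to $\cR(\cS)$ at a first exit time. As the region is open, there is no exit.

(b) We may assume $H_U\ne0$. Then
\[
Q_U(Y_U+yI)=\lim_{s\to\infty}s^{-\dim H_{V\setminus U}}\,Q(Y+yI+sP_{V\setminus U}).
\]
By (a) and openness, this nonconstant polynomial in $y$ is nonnegative and nondecreasing on an open interval containing $[0,\infty)$. Hence it is positive on $[0,\infty)$.

(c) For general $U$, the polynomial $Q(Y+yP_U)$ has degree $\dim H_U$. Its leading coefficient is $Q_{V\setminus U}(Y_{V\setminus U})$, which is positive by (b). The numerator of $g$ has smaller degree, and its coefficient of $y^{\dim H_U-1}$ is $\tr A$ times the same number. So $yg(y)\to\tr A$. Applying Lemma~\ref{lem:stable} to $Y+yP_U+i\theta I$ and letting $\theta\downarrow0$ gives $\im g\le0$ in the upper half-plane. By (a), $Q(Y+yP_U)>0$ for $y\ge0$. We conclude as in the case $U=V$.
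\end{proof}

\begin{lemma}\label{lem:add}
With $\cS^+$ and $A$ as in~\eqref{eq:add}, we have $Y\in\cR(\cS^+)$ if and only if $Y\in\cR(\cS)$ and $\partial_AQ(Y)/Q(Y)<1$.
\end{lemma}

\begin{proof}
If $Y\in\cR(\cS)$, then $(\partial_AQ/Q)(Y+yI)$ is nonincreasing for $y\ge0$ by Lemma~\ref{lem:region}(c). In this case the claim follows from~\eqref{eq:add}.

If $Y\notin\cR(\cS)$, let $y_0\ge0$ be the largest root of $Q(Y+yI)$. By~\eqref{eq:pos} and continuity, $\partial_AQ(Y+y_0I)\ge0$. Hence $Q^+(Y+y_0I)\le0$, and $Y\notin\cR(\cS^+)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mss}]
Restriction is covered by Lemma~\ref{lem:region}(b), and deletion by Lemma~\ref{lem:add}. To fix a vector $r$ of $\cS^+$, take $y>\lambda(\cS^+)$. The ratio $\partial_AQ(yI)/Q(yI)$ is less than $1$, and it is the average of the corresponding ratios over the values of $r$. So some value of $r$ keeps $yI$ above the roots. There are finitely many values, so one of them works for a sequence of $y$ decreasing to $\lambda(\cS^+)$. Repeat this for each vector to be fixed.
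\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Throughout, a \emph{barrier} is a matrix $Y=\sum_vx_vP_{\{v\}}$ with real $x_v$. We first show that the low moments of the measure in Lemma~\ref{lem:region}(c) are local. We then bound the cost of adding one vector, and finally add the vectors of $F$ in turn.

\subsubsection*{Locality of the moments}

\begin{lemma}\label{lem:moments}
Let $\cS$ be finite, let $o$ be a node, and put $U=B(o,4\ell+3)$. Let $Y\in\cR(\cS)$ be a barrier, and let $A\succeq0$ be supported on $H_{B(o,1)}$. Let $\mu$ and $\mu_U$ be the measures given by Lemma~\ref{lem:region}(c) for $(\cS,Y)$ and for $(\cS|_U,Y_U)$, with the same $U$ and $A$. Then $\mu$ and $\mu_U$ have the same moments of orders $0,1,\dots,2\ell$.
\end{lemma}

\begin{proof}
Introduce variables $t=(t_v)_{v\in U}$. Put $K=\sum_{v\in U}t_vP_{\{v\}}+P_{V\setminus U}$ and
\[
\Psi(t,z)=\E\det\big(P_U+P_{V\setminus U}Y+K(zA-M)\big).
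\]
At $t=0$ this equals $Q_{V\setminus U}(Y_{V\setminus U})>0$. So $\Phi(t)=\partial_z\Psi(t,0)/\Psi(t,0)$ is analytic near the origin. Dividing the rows belonging to $v\in U$ by $t_v$ shows that, for large $y$,
\[
g(y):=\int\frac{\mu(ds)}{y-s}=\Phi\Big(\big((x_v+y)^{-1}\big)_{v\in U}\Big).
\]
Define $\Phi_U$ and $g_U$ in the same way for $\cS|_U$. We claim that $\Phi$ and $\Phi_U$ have the same Taylor coefficients up to total degree $2\ell+1$.

Consider a monomial of such a degree, and let $W\subset U$ be the set of nodes occurring in it. Then $|W|\le2\ell+1$. To find its coefficient we may set $t_v=0$ for $v\in U\setminus W$. This deletes the rows and columns of those nodes from the determinant.

Let $W_0$ be the set of nodes that can be reached from $W\cap B(o,1)$ by steps of length at most $2$ inside $W$. Then $W_0\subset B(o,4\ell+1)$. So $W_0$ is at distance at least $3$ from
\[
W_1=(W\setminus W_0)\cup(V\setminus U).
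\]
No block of $M_0$ joins $W_0$ to $W_1$, and no ball $B(h(e),1)$ meets both sets. The remaining matrix is therefore block diagonal, and its two blocks are independent. Thus $\Psi$ is a product of a factor for $W_0$ and a factor for $W_1$.

Only the first factor contains $z$, so the second cancels in $\Phi$. The same holds for $\Phi_U$, with the same first factor. This proves the claim.

It follows that $g(y)-g_U(y)=O(y^{-2\ell-2})$. The coefficient of $y^{-j-1}$ in a Stieltjes transform is the $j$th moment of the measure, which proves the lemma.
\end{proof}

\subsubsection*{Adding one vector}

\begin{lemma}\label{lem:one}
Let $\cS$ be finite, and let $\cS^+$ have one more vector, with home $o$. Put $U=B(o,4\ell+3)$, and suppose $\lambda(\cS^+|_U)\le1$. Let $0<\eta\le1/2$, and let $Y\in\cR(\cS)$ be a barrier with $1+\eta\le x_v\le2$ for $v\in U$. Then
\[
Y+\delta P_U\in\cR(\cS^+)\qquad\text{whenever}\quad\delta\ge16\eta^{-1}e^{-2\ell\sqrt\eta}.
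\]
\end{lemma}

\begin{proof}
Let $A=\E\,rr^*$ for the new vector $r$, and take $\mu,\mu_U,g,g_U$ as in Lemma~\ref{lem:moments}. By Lemmas~\ref{lem:region}(a) and~\ref{lem:add}, it suffices to prove $g(\delta)<1$.

We first locate $\mu_U$. For $y>-\eta$ we have $Y_U+yI\in\cR(\cS^+|_U)$, by the hypothesis and Lemma~\ref{lem:region}(a). By Lemma~\ref{lem:add}, $Q_U(Y_U+yI)>0$ and $g_U(y)<1$ for such $y$. For $y<-2$ the matrix $Y_U+yI-M_U$ is negative definite in every outcome, so $Q_U(Y_U+yI)\ne0$. Hence $\mu_U$ is carried by $[-2,-\eta)$, and
\[
\int\frac{\mu_U(ds)}{-\eta-s}\le1 .
\]
On this interval $\frac12\le\frac1{-s}\le\frac{1-\eta/2}{-\eta-s}$. Therefore
\begin{equation}\label{eq:gU}
g_U(\delta)\le g_U(0)\le1-\eta/2,\qquad \tr A\le2g_U(0)<2 .
\end{equation}

Let $T_\ell$ be the Chebyshev polynomial of degree $\ell$, and put
\[
T(s)=T_\ell\Big(\frac{2s+2+\eta}{2-\eta}\Big).
\]
Then $|T|\le1$ on $[-2,-\eta]$. Since $\cosh\sqrt\eta\le1+\eta$, we also have
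\[
T(\delta)\ge T_\ell(1+\eta)\ge\tfrac12e^{\ell\sqrt\eta}.
\]
Write
\[
\frac1{\delta-s}=p(s)+\frac{T(s)^2}{T(\delta)^2(\delta-s)} .
\]
Here $p$ is a polynomial of degree $2\ell-1$, and $p(s)\le1/(\delta-s)$ for $s<\delta$. The measure $\mu$ is positive and carried by the negative axis. Lemma~\ref{lem:moments}, applied to $p$ and to $T^2$, gives
\begin{align*}
g(\delta)&\le\int p\,d\mu+\frac1{\delta T(\delta)^2}\int T^2\,d\mu\\
&=\int p\,d\mu_U+\frac1{\delta T(\delta)^2}\int T^2\,d\mu_U
\ \le\ g_U(\delta)+\frac{\tr A}{\delta T(\delta)^2}.
\end{align*}
By~\eqref{eq:gU}, the right side is less than $1-\eta/2+8\delta^{-1}e^{-2\ell\sqrt\eta}\le1$.
\end{proof}

\subsubsection*{Adding all the vectors}

By Proposition~\ref{prop:mss}, the hypotheses of Theorem~\ref{thm:main} pass to the restriction of $\cS$ to any finite set. So we may assume that $\cS$ is finite, and we discard the vectors that vanish identically. After scaling $M$ we may assume $\lambda=1$.

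Enumerate $F$ as $e_1,\dots,e_N$. Put $U_j=B(h(e_j),R)$, and let $\cS_j$ be $\cS\setminus F$ with $e_1,\dots,e_j$ restored. Put $\delta=\eta/m$, so that~\eqref{eq:cond} reads $\delta\ge16\eta^{-1}e^{-2\ell\sqrt\eta}$. Define the barriers
\[
Y_j=(1+\eta)I+\delta\sum_{i\le j}P_{U_i}.
\]
By (iii), a node lies in at most $m$ of the sets $U_i$. So all diagonal entries of $Y_j$ lie in $[1+\eta,1+2\eta]\subset[1+\eta,2]$.

We show by induction that $Y_j\in\cR(\cS_j)$. For $j=0$ this follows from (i). For $j\ge1$, condition (ii) and Proposition~\ref{prop:mss} give $\lambda(\cS_j|_{U_j})\le1$. Lemma~\ref{lem:one} then takes us from $Y_{j-1}\in\cR(\cS_{j-1})$ to $Y_j\in\cR(\cS_j)$.

Finally, $\cS_N=\cS$ and $Y_N\preceq(1+2\eta)I$. By Lemma~\ref{lem:region}(a), $(1+2\eta)I\in\cR(\cS)$. Hence $\lambda(\cS)\le1+2\eta$, which proves Theorem~\ref{thm:main}.\qed

\end{document}
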